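\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Learn}{\mathsf{Learn}}
\newcommand{\fail}{\mathsf{fail}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Tr}{Tr}

\title{Pseudodeterministic Constructions for All Dense Easy Properties\\ on Every Input Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q\subseteq\{0,1\}^*$ be any polynomial-time property that contains a $1/\poly(n)$ fraction of the $n$-bit strings. We prove unconditionally that there is a randomized algorithm running in time $2^{O(n^{3/4}\log n)}$ which, for \emph{every} large $n$, outputs one fixed $n$-bit string of $Q$ with high probability. The earlier subexponential-time and polynomial-time constructions, due to Oliveira and Santhanam and to Chen, Lu, Oliveira, Ren and Santhanam, are guaranteed to succeed only on infinitely many lengths.

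The result follows from a worst-case theorem. Given any polynomial-size circuit that accepts a $1/\poly(n)$ fraction of its $2^n$ inputs, we find a canonical accepted input within the same time bound. No restriction is placed on the depth of the circuit. The proof combines a hardness versus randomness argument that stays at a single input length with the non-rigidity of Reed--Solomon encoding in characteristic two.
\end{abstract}

\section{Introduction}

Suppose that a noticeable fraction of the $n$-bit strings have some property that can be tested in polynomial time. Random sampling quickly finds such a string, but it finds a different one in each run. Can we find the \emph{same} string in almost every run? Algorithms that do so are called \emph{pseudodeterministic}. They were introduced by Gat and Goldwasser \cite{GG11}, whose leading example was the construction of an $n$-bit prime.

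Oliveira and Santhanam \cite{OS17} gave the first general answer. Every such property has a zero-error pseudodeterministic construction in time $2^{n^\varepsilon}$ that works for infinitely many $n$. Chen, Lu, Oliveira, Ren and Santhanam \cite{CLORS23} reduced the time to a polynomial, with bounded error, again for infinitely many $n$. Both proofs are win-win arguments in which failure at one length is turned into success at another. Neither helps a user who needs a string of a prescribed length.

Obtaining a subexponential-time construction on all lengths was left open in \cite{CLORS23}. To our knowledge, the best published bound on all lengths for a general property is that of exhaustive search.

\subsection{Main Results}

We remove the restriction to infinitely many lengths, for all the properties considered in \cite{OS17,CLORS23}.

\begin{theorem}\label{t:property}
Let $Q\in\mathsf{P}$, and suppose that $|Q\cap\{0,1\}^n|\ge 2^n/n^c$ for some constant $c$ and all large $n$. There are strings $x_n\in Q\cap\{0,1\}^n$ and a randomized algorithm running in time $2^{O(n^{3/4}\log n)}$ that, for every large enough $n$, outputs $x_n$ on input $1^n$ with probability at least $1-2^{-n}$.
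\end{theorem}

For instance, a canonical $n$-bit prime can be produced in this time for every $n\ge2$. The algorithm is explicit and takes no advice. It does not need the property to be uniform either: Theorem \ref{t:property} is a special case of the following worst-case statement.

\begin{theorem}\label{t:circuit}
For every integer $c\ge1$ there is a randomized algorithm with the following behaviour. Its input is a Boolean circuit $C$ with $n$ inputs and at most $n^c$ gates that accepts at least $2^n/n^c$ strings. It runs in time $2^{O(n^{3/4}\log n)}$, and with probability at least $1-2^{-n}$ it outputs a string $x_C$ that depends only on $C$ and satisfies $C(x_C)=1$.
\end{theorem}

Thus every search problem with dense, efficiently checkable solutions can be solved pseudodeterministically on \emph{all instances}, in time subexponential in the length of a solution (Corollary \ref{c:search}).

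Since our algorithms keep their promise on every length, they can be derandomized under assumptions about languages alone. The Polymath project on finding primes asked what $\mathsf{P}=\mathsf{BPP}$ implies for such constructions, and \cite{OS17} gave an answer for infinitely many lengths. We obtain one for all lengths.

\begin{theorem}\label{t:conditional}
If $\mathsf{P}=\mathsf{BPP}$, the construction in Theorem \ref{t:property} can be made deterministic. If $\mathsf{ZPP}=\mathsf{BPP}$, it can be made zero-error. In both cases the running time remains $2^{O(n^{3/4}\log n)}$.
\end{theorem}

The statement one would most like is polynomial time on every length, and we do not prove it. We also do not reach the bound $2^{n^\varepsilon}$ or the zero-error guarantee that \cite{OS17} obtains on infinitely many lengths. Section \ref{s:further} explains where the exponent $3/4$ comes from.

\subsection{Related Work}

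The closest results are \cite{OS17} and \cite{CLORS23}, described above. For primes, the method of Lagarias and Odlyzko \cite{LO87} works deterministically on all lengths in time $2^{n/2+o(n)}$.

Two barriers apply to results on all lengths. Goldwasser, Impagliazzo, Pitassi and Santhanam \cite{GIPS21} showed that pseudodeterministically finding a $1$ in a half-dense string of length $N$ takes $\Omega(\sqrt N)$ queries. So Theorem \ref{t:circuit} is false for algorithms that use $C$ as a black box. Hirahara, Lu and Ren \cite{HLR23} showed that extending \cite{OS17} to all lengths by a proof that holds relative to every $\mathsf{PSPACE}$ oracle would imply $\mathsf{NP}\ne\mathsf{L}$. Our proof processes $C$ gate by gate, and it does not apply to circuits with oracle gates.

We borrow three tools.
\begin{itemize}
\item Learning a sequence of low-degree polynomials, each from the preceding ones, goes back to Impagliazzo and Wigderson \cite{IW01} and Trevisan and Vadhan \cite{TV07}. Chen and Tell \cite{CT21} developed it for the layers of a computation, arithmetized as in \cite{GKR15}.
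\item Our generator and its reconstruction are a variant of those of Ta-Shma, Zuckerman and Safra \cite{TZS06} and Shaltiel and Umans \cite{SU05}. The use of two intersecting curves is from \cite{SU05}.
\item Matrices of the form $f(x+y)$ over $\F_2^k$ are close to matrices of low rank. This was observed by Dvir and Edelman \cite{DE19}, using the lemma of Croot, Lev and Pach \cite{CLP17} and following Alman and Williams \cite{AW17}.
\end{itemize}
We prove the versions that we need. Our contribution is the recursion that combines them at one input length, and the use of non-rigidity to make that recursion terminate for circuits of arbitrary depth.

\subsection{Techniques}

Sampling tells us whether a set of strings contains many accepted strings or none. Between these two cases its answer is unpredictable, and a search guided by it is not pseudodeterministic. We guide the search instead by a predicate that can be decided \emph{exactly}.

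\medskip\noindent\textbf{Hit or learn.} To a low-degree polynomial $P$ on $\F^m$ we attach roughly $|\F|^m$ candidate strings. Either $C$ accepts a candidate, or we can learn a small program for $P$ from few queries.

\medskip\noindent\textbf{A finite tree of polynomials.} To decide whether $C$ accepts a candidate of $P$, consider for each gate the table of its values on all the candidates. It suffices to evaluate the low-degree extension of the output table at random points. We compute these extensions with the help of auxiliary polynomials, the \emph{children} of $P$, which we try to learn one after another. If learning fails, then $C$ accepts a candidate of a child. That is as useful as a candidate of $P$, so we ask whether $C$ accepts a candidate of $P$ \emph{or of any descendant}. This question can be answered exactly, provided that the tree of descendants is finite and small.

\medskip\noindent\textbf{Making the children smaller.} The table of a gate is at least as large as $P$, so its extension cannot serve as a child. But we can compute any single entry of the table directly. The extension map is a sparse matrix plus matrices of low rank. We apply the sparse part directly, and learn only the low-rank parts. These are much smaller than $P$.

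\medskip\noindent\textbf{The search.} We repeatedly move to a smaller polynomial on which the predicate holds. Moving to a child could multiply the cost of evaluation at every step. To prevent this we first try to fix a variable, which costs nothing. If no such restriction satisfies the predicate, then the current polynomial can be learned, and the cost of evaluating it is reset.

\section{Preliminaries}

\subsection{Basic Definitions and Notation}

Logarithms are in base $2$, and $[n]=\{1,\dots,n\}$. Circuits have fan-in two. For a field $\F$ of size $2^\ell$, the trace $\Tr(a)=\sum_{j<\ell}a^{2^j}$ takes values in $\{0,1\}$. Every $\F_2$-linear functional on $\F$ has the form $a\mapsto\Tr(\eta a)$ with $\eta\in\F$. A \emph{curve} of degree less than $D$ is a map $\F\to\F^m$ whose coordinates are polynomials of degree less than $D$. If the curve is uniformly random, then its values are uniform and $D$-wise independent.

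\subsection{Technical Results}

We use four standard results. In each, $\F$ has characteristic two.

\begin{theorem}[Small-bias sets \cite{AGHP92}]\label{t:bias}
Given $\xi>0$, one can construct in deterministic time $\poly(\log|\F|,1/\xi)$ a multiset $\cA\subseteq\F$ such that $|\mathbb{E}_{\alpha\in\cA}(-1)^{\Tr(\alpha a)}|\le\xi$ for every $a\ne0$.
\end{theorem}

\begin{theorem}[List recovery \cite{Sud97,GS99}]\label{t:sudan}
Given at most $N$ points of $\F^2$, an integer $1\le\Delta\le N$ and a number $A\ge2\sqrt{\Delta N}$, one can list in deterministic time $\poly(N,|\F|)$ all polynomials of degree at most $\Delta$ whose graphs contain at least $A$ of the points.
\end{theorem}

\begin{theorem}[Tail bound \cite{BR94}]\label{t:tail}
Let $D\ge4$ be even, and let $X$ be a sum of $D$-wise independent $[0,1]$-valued variables, with mean $\mu$. For every $A>0$,
$\Pr[|X-\mu|\ge A]\le8\big((D\mu+D^2)/A^2\big)^{D/2}$.
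\end{theorem}

\begin{theorem}[Self-correction, cf.~\cite{GS92}]\label{t:correct}
Let $|\F|\ge16$, and let $P\colon\F^m\to\F$ have total degree less than $|\F|/4$. Given an oracle that agrees with $P$ on at least $19/20$ of the points, one can compute $P(x)$ at any $x$, with error probability $2^{-s}$, in time $\poly(|\F|,m,s)$.
\end{theorem}

\section{Pseudodeterministic Constructions}

Throughout this section, $c$ and $C$ are as in Theorem \ref{t:circuit}. We assume that $n$ is large enough in terms of $c$, since smaller inputs can be handled by exhaustive search.

\subsection{Parameters and Candidate Strings}

Put
\[
\varepsilon=n^{-c-1},\qquad T=3n/\varepsilon,\qquad L=8T/\varepsilon^2,\qquad
\gamma=\lceil\log(n^3L/\varepsilon^2)\rceil,
\]
\[
k=\lceil n^{3/4}\log n\rceil,\qquad h=2^k,\qquad q=2^{k+\gamma},\qquad
M=\lceil n/k\rceil+1,\qquad\kappa=n^{1/4}\log n .
\]
Then $\gamma=O(\log n)$ and $M=O(n^{1/4}/\log n)$. In particular,
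\begin{equation}\label{e:sizes}
2^{\gamma M}=2^{O(n^{1/4})},\qquad n^M\le q,\qquad hq^M\le2^{2n}.
\end{equation}
Our goal is running time $q^{O(1)}$. All implied constants depend only on $c$.

Let $\F$ be the field of size $q$, let $H\subseteq\F$ be an additive subgroup of size $h$, and let $\theta$ generate $\F^\times$. Let $\cA$ be given by Theorem \ref{t:bias} with $\xi=\varepsilon^2/8$, so that $|\cA|=\poly(n)$. These objects, and all orderings used below, are chosen by fixed deterministic procedures in time $q^{O(1)}$.

For $1\le m\le M$, let $\cP_m$ be the set of polynomials over $\F$ in $m$ variables with degree less than $2h$ in each variable. For $i\in[m]$, let $\theta_i\colon\F^m\to\F^m$ multiply the $i$-th coordinate by $\theta$.

\begin{definition}
The \emph{candidates} of $P\in\cP_m$ in direction $i\in[m]$ are the $n$-bit strings
\[
w(P,i,\alpha,x)=\Big(\Tr\big(\alpha P(\theta_i^{\,r}x)\big)\Big)_{r=1}^{n},\qquad\alpha\in\cA,\ x\in\F^m .
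\]
We say that $P$ \emph{hits} $C$ if $C$ accepts some candidate of $P$, in any direction.
\end{definition}

An \emph{evaluator} for $P$ is a randomized program that, on each $x\in\F^m$, outputs $P(x)$ with probability at least $1-2^{-2n}$.

\subsection{Learning Polynomials that Do Not Hit}

\begin{lemma}\label{l:learn}
There is a randomized algorithm $\Learn$ that is given $C$ and oracle access to $P\in\cP_m$, and runs in time $q^{O(1)}$. It outputs either $\fail$ or an oracle-free program of size and running time $q^{O(1)}$. Except with probability $2^{-2n}$, both of the following hold:
\begin{enumerate}
\item[(i)] if it outputs a program, then the program is an evaluator for $P$;
\item[(ii)] if $P$ does not hit $C$, then it does not output $\fail$.
\end{enumerate}
\end{lemma}

\begin{proof}
Steps 1--3 build a deterministic program $\widetilde P$. We analyse them assuming that $P$ does not hit $C$, but their time bounds hold in any case.

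\medskip\noindent\emph{Step 1: a predictor.}
Sample $T$ independent uniform pairs $(r,\omega)\in[n]\times\{0,1\}^n$. For each pair and each $a_1,\dots,a_{n-1}\in\F$, define
\[
\pi(\alpha)=\omega_r\oplus C\big(\Tr(\alpha a_{r-1}),\dots,\Tr(\alpha a_1),\omega_r,\dots,\omega_n\big).
\]
Let $\Lambda(a_1,\dots,a_{n-1})$ be the set of $a\in\F$ such that, for some sampled pair,
\[
\Pr_{\alpha\in\cA}[\pi(\alpha)=\Tr(\alpha a)]\ge\tfrac12+\tfrac\varepsilon4 .
\]
This set can be computed in time $q^{O(1)}$. Suppose that one pair contributes $\ell$ elements. Each of the functions $\alpha\mapsto(-1)^{\Tr(\alpha a)}$ for these elements has correlation at least $\varepsilon/2$ with $(-1)^{\pi}$, and their pairwise correlations are at most $\varepsilon^2/8$. Cauchy--Schwarz gives $(\ell\varepsilon/2)^2\le\ell+\ell^2\varepsilon^2/8$, so $\ell\le8/\varepsilon^2$. Hence $|\Lambda(\cdot)|\le L$ always.

For $i\in[m]$, let
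\[
X_i=\big\{x\in\F^m: P(x)\in\Lambda\big(P(\theta_i^{-1}x),\dots,P(\theta_i^{-(n-1)}x)\big)\big\}.
\]
We claim that, except with probability $me^{-3n}$, every $X_i$ has density at least $\varepsilon/2$.

Fix $i$. Let $p_r$ be the probability that $C$ accepts the string formed by the first $r$ bits of $w(P,i,\alpha,x)$, for uniform $\alpha$ and $x$, followed by $n-r$ uniform bits. Then $p_0\ge n^{-c}$ and $p_n=0$. Now take $a_j=P(\theta_i^{-j}x)$, and recall that $\theta_i$ permutes $\F^m$. For fixed $r$ and uniform $\omega,\alpha,x$, we split according to whether $\omega_r$ equals $\Tr(\alpha P(x))$, and get
\[
\Pr\big[\pi(\alpha)=\Tr(\alpha P(x))\big]=\tfrac12(1-p_r)+\big(p_{r-1}-\tfrac12p_r\big)=\tfrac12+p_{r-1}-p_r .
\]
The average over $r$ is at least $1/2+\varepsilon$. So at least an $\varepsilon$ fraction of the pairs $(r,\omega)$ achieve agreement at least $1/2+\varepsilon/2$ over $\alpha$ and $x$. One of them is sampled, except with probability $(1-\varepsilon)^T\le e^{-3n}$. For such a pair, at least an $\varepsilon/2$ fraction of the points $x$ have agreement at least $1/2+\varepsilon/4$ over $\alpha$, and these points lie in $X_i$. This proves the claim. Fix $\Lambda$ satisfying it.

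\medskip\noindent\emph{Step 2: two curves.}
Let $D=2n(m+1)$. Choose uniformly random disjoint sets $B_0,\dots,B_m\subseteq\F$ of size $2n$ each, and independently a uniformly random curve $\Gamma_1$ of degree less than $D$. Let $\Gamma_2$ be the unique curve of degree less than $D$ with
\[
\Gamma_2(z)=\Gamma_1(z)\quad(z\in B_0),\qquad\qquad\Gamma_2(z)=\theta_i\Gamma_1(z)\quad(z\in B_i,\ i\in[m]).
\]
For fixed sets $B_i$, the map $\Gamma_1\mapsto\Gamma_2$ is a bijection. Hence each curve, taken by itself, is uniform and independent of $(B_0,\dots,B_m)$.

For $e\in(\mathbb Z/(q-1))^m$, write $\theta^e=\theta_1^{e_1}\cdots\theta_m^{e_m}$ and $f_b^e(z)=P(\theta^e\Gamma_b(z))$, where $b\in\{1,2\}$. These polynomials have degree less than $2hmD\le\Delta:=hn^2$. Writing $\mathbf 1_i$ for the $i$-th unit vector, we have
\begin{equation}\label{e:meet}
f_1^e=f_2^{e-\mathbf 1_i}\ \text{ on }B_i,\qquad\qquad f_2^e=f_1^e\ \text{ on }B_0 .
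\end{equation}

A \emph{move} in direction $i$ computes $(f_1^e,f_2^e)$ from the pairs at $e-\mathbf 1_i,\dots,e-(n-1)\mathbf 1_i$, as follows. For each $b$, form the at most $qL$ points
\[
(z,a),\qquad z\in\F,\quad a\in\Lambda\big(f_b^{e-\mathbf 1_i}(z),\dots,f_b^{e-(n-1)\mathbf 1_i}(z)\big).
\]
List all polynomials of degree at most $\Delta$ through at least $\varepsilon q/4$ of them. Theorem \ref{t:sudan} applies because $\varepsilon^2q\ge64\Delta L$. From the first list select the member that agrees with $f_2^{e-\mathbf 1_i}$ on $B_i$. From the second list select the member that agrees with the first selection on $B_0$.

Fix $e,i,b$, and consider the list computed from the correct earlier pairs. The curve $\theta^e\Gamma_b$ is uniform. By Theorem \ref{t:tail}, it has at least $\varepsilon q/4$ parameter values mapped into $X_i$, except with probability
\[
8\big(32D/(\varepsilon^2q)\big)^{D/2}\le8q^{-D/4}\le8q^{-n}.
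\]
In that case the list contains $f_b^e$. The list has $q^{O(1)}$ members and is determined by $\Gamma_b$, so it is independent of the sets $B_j$. A member other than $f_b^e$ agrees with $f_b^e$ on a given $B_j$ with probability at most $(\Delta/q)^{2n}\le n^{-2n}$. There are at most $2mq^m\le2^{2n}$ triples $(e,i,b)$. By (\ref{e:meet}) and a union bound, except with probability $2^{-3n}$, \emph{every} move has a unique selection and is correct.

\medskip\noindent\emph{Step 3: the program $\widetilde P$.}
Query the oracle to obtain and store the pairs $(f_1^e,f_2^e)$ for all $e\in\{0,\dots,n-1\}^m$. This takes at most $2qn^m\le2q^2$ queries. Except with probability $mq^{-D}$, no coordinate of $\Gamma_1$ is the zero polynomial. Since $mD<q$, there is then some $z_0$ with $\Gamma_1(z_0)\in(\F^\times)^m$.

On input $x\in(\F^\times)^m$, the program finds $e$ with $\theta^e\Gamma_1(z_0)=x$, by trying all values in each coordinate. It then works in $m$ stages. Before stage $i$ it holds the pairs indexed by
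\[
\{e_1\}\times\dots\times\{e_{i-1}\}\times\{0,\dots,n-1\}^{m-i+1}.
\]
For each setting of the last $m-i$ indices, at most $q$ moves in direction $i$ bring the $i$-th index to $e_i$. After stage $m$ it outputs $f_1^e(z_0)$. There are at most $mqn^m$ moves, so the time is $q^{O(1)}$. If $x$ has a zero coordinate, or $z_0$ does not exist, or a selection is missing or not unique, the program outputs $0$.

We conclude that if $P$ does not hit $C$, then $\widetilde P=P$ on $(\F^\times)^m$, except with probability $3\cdot2^{-3n}$. This set contains all but an $m/q$ fraction of $\F^m$.

\medskip\noindent\emph{Step 4: checking.}
Compare $\widetilde P$ with the oracle at $O(n)$ random points, and output $\fail$ if they differ on more than $1/40$ of the sample. Except with probability $2^{-3n}$, this test passes if the true distance is at most $m/q$, and fails if it exceeds $1/20$. If the test passes, output the self-corrector of Theorem \ref{t:correct} applied to $\widetilde P$, with $s=2n$. The total degree of $P$ is less than $2hm<q/4$, so (i) and (ii) follow.
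\end{proof}

\subsection{Low-Degree Extension Is Not Rigid}

For $y\in H$, let $\delta_y$ be the polynomial of degree less than $h$ that equals $1$ at $y$ and vanishes on the rest of $H$. Let $E$ be the $q\times h$ matrix $E(x,y)=\delta_y(x)$. For a table $u\colon H^m\to\F$, the vector $E^{\otimes m}u$ lists the values of the unique polynomial $\widehat u$ that extends $u$ and has degree less than $h$ in each variable.

The next lemma is the argument of \cite{DE19}, with the parameters that we need.

\begin{lemma}\label{l:rigid}
In deterministic time $q^{O(1)}$ one can write $E=W+UV$, where $V$ has $R=\lfloor h2^{-2\kappa}\rfloor$ rows, every row of $W$ has at most $\sigma$ nonzero entries, and $\sigma^M=q^{O(1)}$.
\end{lemma}

\begin{proof}
Since $H$ is a group and the characteristic is two, $\delta_y(x)=\delta_0(x+y)$. Split the rows of $E$ into the $2^\gamma$ cosets $\beta+H$, and identify $H$ with $\F_2^k$. The block of a coset has entries $f(x+y)$, for $x,y\in\F_2^k$, where $f(x)=\delta_0(\beta+x)$.

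Let $d=\lceil\sqrt n\log n\rceil$. Write $f$ as a multilinear polynomial over $\F$ in the $k$ bits of its argument. Split it as $f=f_1+f_2$, where $f_1$ consists of the monomials of degree greater than $k-2d$.

The function $f_1$ vanishes at every point with at least $2d$ zero coordinates. So each row of $(f_1(x+y))_{x,y}$ has at most $\sigma=(k+1)^{2d}$ nonzero entries. These blocks form $W$, and
\[
\log\sigma^M=2dM\log(k+1)=O(n^{3/4}\log n)=O(k).
\]

Expanding $f_2(x+y)$ gives multilinear monomials $x^Iy^J$ with $|I|+|J|\le k-2d$. Thus one of $I,J$ has size at most $k/2-d$. Group the monomials by this smaller set. By Hoeffding's inequality, the matrix $(f_2(x+y))_{x,y}$ has rank at most
\[
2\cdot\big|\{I\subseteq[k]:|I|\le k/2-d\}\big|\le2h\,e^{-2d^2/k}.
\]
Now $2d^2/k\ge(2-o(1))\kappa$ and $\gamma=o(\kappa)$. Hence $E-W$ has rank at most $2^{\gamma+1}he^{-2d^2/k}\le h2^{-2\kappa}$. Gaussian elimination, followed by padding with zeros, gives $U$ and $V$.
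\end{proof}

\subsection{Bundles and Their Children}

\begin{definition}
A \emph{bundle} $Y$ is a list of $J$ polynomials in $\cP_m$, where $1\le J\le h$ and $1\le m\le M$. Its \emph{weight} is $\|Y\|=Jq^m$. It \emph{hits} $C$ if one of its members does. It is a \emph{leaf} if $m=1$.
\end{definition}

Oracle access to a bundle means oracle access to each member, and learning a bundle means running $\Learn$ on each member. By (\ref{e:sizes}), all weights lie between $q$ and $2^{2n}$.

For $2\le m\le M$, a list of $J'\le h^2$ polynomials in $\cP_{m-1}$ can be \emph{packed} into a bundle. If $J'\le h$, we leave the list as it is. Otherwise we pad it with zeros to a multiple of $h$, cut it into groups $(Z_y)_{y\in H}$, and replace each group by
\[
\sum_{y\in H}\delta_y(x_m)\,Z_y(x_1,\dots,x_{m-1})\in\cP_m .
\]
In both cases the weight is at most $2^{\gamma+1}J'q^{m-1}$. Oracle access to the list and to its packing can simulate each other in time $q^{O(1)}$.

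\begin{lemma}\label{l:children}
To each bundle $Y$ that is not a leaf we can assign a sequence of $\poly(n)$ bundles, its \emph{children}, determined by $Y$ and $C$, such that:
\begin{enumerate}
\item[(i)] every child has weight at most $2^{-\kappa}\|Y\|$;
\item[(ii)] every child can be evaluated in deterministic time $q^{O(1)}$, given oracle access to $Y$ and to the earlier children;
\item[(iii)] given oracle access to $Y$ and to all its children, one can decide whether $Y$ hits $C$ in time $q^{O(1)}$, with error probability at most $2^{-2n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ have $J$ members and $m\ge2$ variables. From $C$ build an arithmetic circuit $C^*$ over $\F$ of size $\poly(n)$, with binary $+$ and $\times$ gates and the constant $1$, such that
\[
C^*(a_1,\dots,a_n)=C(\Tr a_1,\dots,\Tr a_n)\qquad\text{for all }a\in\F^n .
\]
The traces are computed by squarings and additions, and each Boolean gate by a polynomial over $\F_2$. Order the gates topologically.

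\medskip\noindent\emph{Gate tables.}
A \emph{test} is a tuple $\tau=(P,i,\alpha,\beta)$, where $P$ is a member of $Y$, $i\in[m]$, $\alpha\in\cA$, and $\beta$ is the chosen representative of a coset of $H^m$ in $\F^m$. By (\ref{e:sizes}), the number of tests is
\begin{equation}\label{e:tests}
Jm|\cA|2^{\gamma m}=J\cdot2^{O(n^{1/4})}\le J\cdot2^{\kappa-\gamma-1}.
\end{equation}
For a gate $g$ and $y\in H^m$, let $u_{\tau,g}(y)$ be the value of $g$ when the $r$-th input of $C^*$ is $\alpha P(\theta_i^{\,r}(\beta+y))$, for each $r\in[n]$. Any one such value can be computed with $n$ queries to $Y$. At the output gate we have
\begin{equation}\label{e:output}
u_{\tau,\mathrm{out}}(y)=C\big(w(P,i,\alpha,\beta+y)\big).
\end{equation}
Define also
\[
G_{\tau,g}(x)=
\begin{cases}
\alpha P(\theta_i^{\,r}(\beta+x))&\text{if $g$ is the $r$-th input},\\
1&\text{if $g$ is the constant},\\
\widehat u_{\tau,g'}(x)+\widehat u_{\tau,g''}(x)&\text{if }g=g'+g'',\\
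\widehat u_{\tau,g'}(x)\cdot\widehat u_{\tau,g''}(x)&\text{if }g=g'\times g''.
\end{cases}
\]
In every case $G_{\tau,g}\in\cP_m$, and $G_{\tau,g}$ agrees with $u_{\tau,g}$ on $H^m$.

\medskip\noindent\emph{The children.}
For $j\in[m]$ and $\rho\in[R]$, define a polynomial in the $m-1$ variables other than $x_j$ by
\begin{equation}\label{e:contract}
Z^0_{\tau,g,j,\rho}=\sum_{y\in H}V(\rho,y)\;G_{\tau,g}\big|_{x_j=y}.
\end{equation}
For $p=1,\dots,m-1$, let $z$ be the $p$-th of these variables, and put
\begin{equation}\label{e:reduce}
Z^p_{\tau,g,j,\rho}=\sum_{y\in H}\delta_y(z)\;Z^{p-1}_{\tau,g,j,\rho}\big|_{z=y}.
\end{equation}
All these polynomials lie in $\cP_{m-1}$. Step (\ref{e:reduce}) makes the degree in $z$ less than $h$, does not raise the other degrees, and preserves the values on $H^{m-1}$. Therefore $Z^{m-1}_{\tau,g,j,\rho}$ is the extension, of degree less than $h$ in each variable, of the table
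\begin{equation}\label{e:narrow}
(y_\ell)_{\ell\ne j}\ \longmapsto\ \sum_{y_j\in H}V(\rho,y_j)\,u_{\tau,g}(y_1,\dots,y_m).
\end{equation}

The child $Y_{g,j,p}$ is the packing of the list $(Z^p_{\tau,g,j,\rho})_{\tau,\rho}$. We order the children lexicographically by $(g,j,p)$. There are $\poly(n)$ of them. By (\ref{e:tests}) and Lemma \ref{l:rigid}, each list has length
\[
J'\le J\,2^{\kappa-\gamma-1}\cdot h2^{-2\kappa}=Jh\,2^{-\kappa-\gamma-1}\le h^2 .
\]
So packing applies, and it gives weight at most $Jhq^{m-1}2^{-\kappa}\le2^{-\kappa}\|Y\|$. This proves (i).

\medskip\noindent\emph{Evaluating an extension.}
Since $E-W=UV$, telescoping gives
\[
E^{\otimes m}=W^{\otimes m}+\sum_{j=1}^mE^{\otimes(j-1)}\otimes UV\otimes W^{\otimes(m-j)}.
\]
Apply this to $u_{\tau,g}$ and use (\ref{e:narrow}). For every $x\in\F^m$,
\begin{multline}\label{e:main}
\widehat u_{\tau,g}(x)=\sum_{y\in H^m}\Big(\prod_{\ell=1}^mW(x_\ell,y_\ell)\Big)u_{\tau,g}(y)\\
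+\sum_{j=1}^m\sum_{\rho=1}^RU(x_j,\rho)\sum_{y_{j+1},\dots,y_m\in H}\Big(\prod_{\ell>j}W(x_\ell,y_\ell)\Big)\,
Z^{m-1}_{\tau,g,j,\rho}(x_1,\dots,x_{j-1},y_{j+1},\dots,y_m).
\end{multline}
At most $(1+mR)\sigma^m=q^{O(1)}$ terms have a nonzero coefficient, and they can be enumerated from the rows of $W$. Thus $\widehat u_{\tau,g}$ can be evaluated in time $q^{O(1)}$ from oracles for $Y$ and for the children $Y_{g,j,m-1}$, $j\in[m]$. There is no recursion here, because each value $u_{\tau,g}(y)$ is computed directly from $Y$.

\medskip\noindent\emph{Proof of (ii).}
For $p\ge1$, use (\ref{e:reduce}) and the preceding child. For $p=0$, use (\ref{e:contract}), which needs $h$ values of $G_{\tau,g}$. Each value of $G_{\tau,g}$ is a constant, or comes from one query to $Y$, or comes from two applications of (\ref{e:main}) to earlier gates.

\medskip\noindent\emph{Proof of (iii).}
By (\ref{e:output}), $Y$ hits $C$ if and only if $\widehat u_{\tau,\mathrm{out}}\ne0$ for some test $\tau$. This polynomial has total degree less than $hm\le q/2$. If it is nonzero, then it is nonzero on at least half of $\F^m$. For each $\tau$ we evaluate it at $2n$ random points using (\ref{e:main}), and we report a hit if some value is nonzero.
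\end{proof}

\subsection{An Exactly Decidable Predicate}

Leaves have no children. By Lemma \ref{l:children}(i), the tree formed by a bundle and its descendants has depth at most $2n/\kappa$. Hence its size is at most
\begin{equation}\label{e:tree}
\poly(n)^{2n/\kappa}=2^{O(n^{3/4})}\le q .
\end{equation}

\begin{definition}
A bundle is \emph{live} if it, or one of its descendants, hits $C$.
\end{definition}

The next lemma makes no assumption on the number of accepted candidates. This is what makes the final algorithm pseudodeterministic.

\begin{lemma}\label{l:decide}
Given oracle access to any bundle $Y$, one can decide whether $Y$ is live in time $q^{O(1)}$, with error probability at most $q^{O(1)}2^{-2n}$.
\end{lemma}

\begin{proof}
We traverse the tree of $Y$ depth first. At the root we use the oracle, and at every other node we use the programs learned for that node. A node $Y'$ is visited as follows.
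\begin{enumerate}
\item If $Y'$ is a leaf, read its at most $hq$ values and check all its candidates. If one is accepted, halt and answer ``live''.
\item Otherwise, take the children $Z$ of $Y'$ in order. Learn $Z$, answering the queries of $\Learn$ by Lemma \ref{l:children}(ii). If $\Learn$ outputs $\fail$, halt and answer ``live''. If not, store the programs and visit $Z$.
\item After the last child, run the test of Lemma \ref{l:children}(iii) on $Y'$. If it reports a hit, halt and answer ``live''.
\end{enumerate}
If the traversal ends without halting, answer ``not live''.

The learned programs make no oracle calls, and their time bound does not depend on the depth of the node. So each node costs time $q^{O(1)}$, and by (\ref{e:tree}) so does the whole traversal.

There are $q^{O(1)}$ runs of $\Learn$, calls to evaluators, and tests. When its oracle answers are correct, each violates its guarantee with probability at most $2^{-2n}$. Considering the first violation, we see that none occurs, except with probability $q^{O(1)}2^{-2n}$.

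Suppose that none occurs. If the algorithm halts early, then either it has found that a node hits $C$, or $\Learn$ has failed on a node. In the second case that node hits $C$ by Lemma \ref{l:learn}(ii). So $Y$ is live. If the algorithm does not halt early, then every node was correctly found not to hit $C$, and $Y$ is not live.
\end{proof}

\subsection{The Construction}

Let $Y$ be a bundle that is not a leaf. A \emph{slice} of $Y$ is a bundle obtained by fixing $x_1$, or fixing $x_2$, to one element of $\F$ in all members. There are $2q$ slices, each of weight $\|Y\|/q\le2^{-\kappa}\|Y\|$.

A candidate in direction $i$ reads its polynomial at points that differ only in coordinate $i$. It is therefore a candidate of a slice that fixes $x_1$ if $i\ne1$, and of a slice that fixes $x_2$ if $i=1$. Consequently,
\begin{equation}\label{e:slice}
\text{if no slice of $Y$ is live, then $Y$ does not hit $C$.}
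\end{equation}

\begin{theorem}[Restatement of Theorem \ref{t:circuit}]
For each circuit $C$ as above there is a string $x_C$ with $C(x_C)=1$ that is found from $C$, with probability at least $1-2^{-n}$, by a randomized algorithm running in time $q^{O(1)}=2^{O(n^{3/4}\log n)}$.
\end{theorem}

\begin{proof}
\emph{The first bundle.}
Since $(M-1)\log q\ge n$, we can choose $n$ distinct coordinate functionals of the $\F_2$-space $\F^{M-1}$. Write them as $x\mapsto\Tr(\eta_rx_{j(r)})$ for $r\in[n]$. Let $\lambda_r$ be the polynomial of degree less than $n$ with $\lambda_r(\theta^r)=1$ and $\lambda_r(\theta^{s})=0$ for $s\in[n]\setminus\{r\}$. Let $\alpha_0$ be the first nonzero element of $\cA$. Let $Y_0$ consist of the single polynomial
\[
P_0(x_1,\dots,x_{M-1},z)=\alpha_0^{-1}\sum_{r=1}^n\lambda_r(z)\,\eta_r\,x_{j(r)}\in\cP_M .
\]
The $r$-th bit of $w(P_0,M,\alpha_0,(x,1))$ is $\Tr(\eta_rx_{j(r)})$. So every $n$-bit string is a candidate of $P_0$, and $Y_0$ is live.

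\medskip\noindent\emph{The canonical output.}
Given a live bundle $Y_t$ that is not a leaf, define $Y_{t+1}$ as follows.
\begin{enumerate}
\item[(a)] If $Y_t$ has a live slice, then $Y_{t+1}$ is the first live slice.
\item[(b)] Otherwise $Y_t$ does not hit $C$, by (\ref{e:slice}). Being live, it has a live child, and $Y_{t+1}$ is the first live child.
\end{enumerate}
Each step divides the weight by at least $2^\kappa$, so we reach a live leaf within $2n/\kappa$ steps. A live leaf hits $C$. Let $x_C$ be the lexicographically first of its candidates that $C$ accepts. This definition involves no randomness.

\medskip\noindent\emph{The algorithm.}
We maintain a routine that evaluates $Y_t$, starting with the formula for $P_0$. In step $t$, apply Lemma \ref{l:decide} to the slices of $Y_t$ in order. If one is live, we are in case (a). The routine for $Y_{t+1}$ is the old routine with one more argument fixed.

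If no slice is live, we are in case (b). Learn $Y_t$, which succeeds because $Y_t$ does not hit $C$, and discard the old routine. Now take the children $Z$ of $Y_t$ in order. Lemma \ref{l:children}(ii) gives a routine for $Z$ that calls only the programs learned for $Y_t$ and for the earlier children. Use this routine and Lemma \ref{l:decide} to decide whether $Z$ is live. If it is not, then $Z$ does not hit $C$, so we learn $Z$ and continue. If it is, then $Y_{t+1}=Z$ and we keep its routine.

On reaching a leaf, read all its values and output $x_C$.

\medskip\noindent\emph{Analysis.}
Apart from fixed arguments, the current routine is always either the formula for $P_0$ or a single application of Lemma \ref{l:children}(ii) to oracle-free programs produced by $\Learn$. Its running time is therefore $q^{O(1)}$, with an exponent that does not depend on $t$. Each step makes at most $2q+\poly(n)$ applications of Lemma \ref{l:decide} and $h\cdot\poly(n)$ further runs of $\Learn$. So the total time is $q^{O(1)}$, and we abort if this bound is exceeded.

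As in Lemma \ref{l:decide}, the probability that any subroutine violates its guarantee is at most $q^{O(1)}2^{-2n}\le2^{-n}$. If none does, the algorithm follows the sequence $Y_0,Y_1,\dots$ and outputs $x_C$.
\end{proof}

\section{Consequences}

\begin{proof}[Proof of Theorem \ref{t:property}]
From $1^n$ one can deterministically construct, in polynomial time, a circuit $C_n$ that accepts exactly $Q\cap\{0,1\}^n$. Increase $c$ to an integer for which $C_n$ has at most $n^c$ gates for all large $n$. Apply Theorem \ref{t:circuit}, and let $x_n=x_{C_n}$.
\end{proof}

\begin{corollary}
There are $n$-bit primes $p_n$ and a randomized algorithm running in time $2^{O(n^{3/4}\log n)}$ that, for every $n\ge2$, outputs $p_n$ on input $1^n$ with probability at least $1-2^{-n}$.
\end{corollary}

\begin{proof}
The $n$-bit primes have density $\Omega(1/n)$ by the Prime Number Theorem, and primality is in $\mathsf{P}$ \cite{AKS04}. Apply Theorem \ref{t:property}, and handle the finitely many remaining lengths by exhaustive search.
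\end{proof}

\begin{corollary}\label{c:search}
Let $S$ be a polynomial-time relation and let $c$ be a constant. There is a randomized algorithm that is given $1^n$ and an instance $y$ with $|y|\le n^c$, and runs in time $2^{O(n^{3/4}\log n)}$. Whenever at least $2^n/n^c$ strings $x\in\{0,1\}^n$ satisfy $S(y,x)$, it outputs one fixed such string with probability at least $1-2^{-n}$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{t:circuit}, with a larger constant, to a circuit for $x\mapsto S(y,x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:conditional}]
Let $t(n)=2^{O(n^{3/4}\log n)}$ be a time-constructible bound on the running time in Theorem \ref{t:property}, and let $n_0\ge2$ be a length from which that theorem applies. Consider the language of triples $(1^n,1^{t(n)},i)$ such that $n\ge n_0$ and the $i$-th bit of $x_n$ is $1$. The algorithm is pseudodeterministic on every $n\ge n_0$, so this language is in $\mathsf{BPP}$. Under the two hypotheses it is in $\mathsf{P}$ or in $\mathsf{ZPP}$, respectively. Deciding it for each $i\in[n]$ produces $x_n$ in time $\poly(t(n))$.
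\end{proof}

\section{Further Directions}\label{s:further}

\begin{enumerate}
\item Can the time in Theorem \ref{t:property} be made polynomial, or at least $2^{n^\varepsilon}$ for every $\varepsilon>0$? Ignoring logarithmic factors in exponents, our bound arises as follows. With $m$ variables, reading one line costs $2^{n/m}$. The candidates outnumber the coefficients of a polynomial by a factor $2^m$, and the low-rank part in Lemma \ref{l:rigid} must make up for this factor. That requires about $2^{\sqrt n}$ entries in each row of $W$, so (\ref{e:main}) costs $2^{m\sqrt n}$. The two costs balance at $m=n^{1/4}$. A better non-rigidity bound would lower the exponent. However, the scheme pays both $2^{n/m}$ and $2^m$, so going below $2^{\sqrt n}$ would also need a different way of learning.

\item Is there an unconditional zero-error construction on every length in subexponential time? The algorithm of Lemma \ref{l:decide} can err with small probability, and we do not know how to certify its answers.

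\item Does Theorem \ref{t:property} hold for dense properties in $\mathsf{BPP}$? Our children are defined from the gate values of a deterministic test, and a randomized test does not provide canonical gate values.
\end{enumerate}

\end{document}
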